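\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title{$E_0$-Semigroups\\ (Spatiality and Norm Approximation)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $E_0$-semigroup on $B(H)$, including every one of type III, is a limit of spatial $E_0$-semigroups in the completely bounded norm, uniformly for all time. The difference may also be made to vanish in norm as time tends to zero. We prove, on the other hand, that the semigroups of type I are not dense. The main tool is a disentangling theorem for almost decomposable vectors, in which no decay of correlations is assumed.
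\end{abstract}

\section{Introduction}

An \emph{$E_0$-semigroup} on $B(H)$ is a semigroup $\alpha=\{\alpha_t\}_{t\ge0}$ of unital normal $*$-endomorphisms such that $\alpha_0$ is the identity and $t\mapsto\alpha_t(x)$ is ultraweakly continuous for every $x$. It is \emph{spatial} if it has a \emph{unit}, that is, a strongly continuous semigroup of isometries $U_t$ with $\alpha_t(x)U_t=U_tx$. A spatial semigroup is of type I if its units generate its product system, and of type II otherwise. A semigroup without units is of type III. Muhly and Solel \cite{MS} attached a Borel product system to every quantum Markov semigroup and described the subordinates of the semigroup by cocycles of that system. From their point of view, $\alpha$ is spatial when it has a subordinate of the simplest kind, $x\mapsto U_txU_t^*$.

Spatiality is the hypothesis on which most of the structure theory depends. Arveson classified the semigroups of type I \cite{Arv03}, and Powers showed that every spatial semigroup arises, up to cocycle conjugacy, from a CP-flow \cite{Po03}. Nothing comparable is available in type III. Since Powers's first example \cite{Po87}, large families have been found by Tsirelson \cite{Ts03}, by Izumi and Srinivasan \cite{IS} and by Floricel \cite{Fl}, each by a special construction. Our objective is to relate \emph{all} semigroups of type III to the spatial ones. We show (Theorem \ref{main}) that for every $E_0$-semigroup $\alpha$ on $B(H)$ and every $\eta>0$, there is a spatial $E_0$-semigroup $\beta$ on $B(H)$ such that
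\[
\sup_{t\ge0}\|\alpha_t-\beta_t\|_{cb}<\eta\qquad\text{and}\qquad\lim_{t\to0}\|\alpha_t-\beta_t\|_{cb}=0 .
\]
Thus the absence of units is never stable in norm, and Powers's construction reaches every $E_0$-semigroup up to an arbitrarily small error. The word ``spatial'' cannot be replaced by ``type I'': Tsirelson's semigroup of type II built from the zeros of Brownian motion lies at positive distance from all semigroups of type I (Theorem \ref{typeI}).

The main theorem resembles the Weyl--von Neumann theorem, with units in the place of eigenvectors, and Andersen's theorem on continuous nests \cite{An}. It contrasts with the theorem of Buchholz and Roberts \cite{BR}, by which two automorphism groups of a von Neumann algebra satisfying $\|\alpha_t-\beta_t\|\to0$ differ only by a cocycle. Known constructions in type III start from a spatial object and perturb it; see in particular \cite{Iz}. We know of no earlier result that goes in the opposite direction for an arbitrary semigroup.

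A product system always contains vectors that are almost products across every cut of a short interval. Their entanglement is small, but it can be spread over infinitely many scales with no control on its rate of decay. In Section \ref{circuits} we represent such a vector exactly by a circuit of local rotations whose angles are \emph{square} summable over the scales. In Section \ref{cuts} we show that square summability is enough to make the circuit almost a tensor product in operator norm. In Section \ref{spatial} we average the infinitesimal form of the circuit over translations and apply Ekeland's variational principle. A by-product is a disentangling theorem for finite spin chains, with a constant independent of the length and of the dimensions (Theorem \ref{spin}).

Our circuits have the shape of those introduced by Vidal \cite{Vi}. The inductive step, in which isolated errors are corrected and separated pairs of errors are quadratically rare, follows a principle familiar from G\'acs's work \cite{Ga}. States of spin chains have been disentangled by Kapustin, Sopenko and Yang \cite{KSY} and by De Roeck, Fraas and Carvalho \cite{DFC}. Their arguments use rapid decay of correlations, which is not available here. The rotation group on a fibre of a product system is taken from Liebscher \cite{Li}.

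\bigskip
\noindent\textbf{Conventions and Notation}

Hilbert spaces are separable. Intervals are of the form $[x,y)$ and may be unbounded. The constants implied by $\lesssim$ and $O(\cdot)$ are absolute unless we say otherwise, and ``small'' means less than a suitable absolute constant. The $C^1$-norm of a function $F$ on $[0,1]$ is $\sup\|F\|+\sup\|F'\|$; it is submultiplicative. For the basic theory of product systems we refer to \cite{Arv03}.

\section{Chains, Almost Decomposable Vectors,\\ and their Circuits}\label{circuits}

\begin{definition}
A \emph{chain} on a Hilbert space $\HH$ is an increasing family $\{N_t\}_{t\in\mathbb R}$ of type I subfactors of $B(\HH)$, with $N_t=\mathbb C1$ for $t\le0$ and $N_t=B(\HH)$ for $t\ge1$, such that $t\mapsto T_t$ is weakly Borel. Here, if $\HH=\mathcal K\otimes\mathcal K'$ and $N_t=B(\mathcal K)\otimes1$, then $T_t$ is the unitary on $\HH\otimes\HH$ that interchanges the two copies of $\mathcal K$.
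\end{definition}

For $J=[x,y)$ write $A(J)=N_x'\cap N_y=B(\HH_J)$. A finite partition of $\mathbb R$ into intervals decomposes $\HH$ as the tensor product of the corresponding spaces $\HH_J$, and $\HH_J=\mathbb C$ if $J$ misses $[0,1)$. Put $T_J=T_xT_y$ and
\[
D_J(\varphi)=(1-T_J)(\varphi\otimes\varphi),\qquad e_J(\varphi)=\|D_J(\varphi)\|^2 .
\]
If $\varphi$ is a unit vector with reduced density $\rho_J$ on $\HH_J$, then $e_J(\varphi)=2(1-\operatorname{Tr}\rho_J^2)$. Hence the largest eigenvalue of $\rho_J$ is at least $1-e_J(\varphi)/2$. We call a unit vector $\psi$ \emph{$\eps$-decomposable} if $e_J(\psi)\le\eps^2$ for all intervals $J$. Fix such a vector, with $\eps$ small.

Let $\ell_n=100^{-n}$, and call $B_{n,j}=[j\ell_n,(j+1)\ell_n)$ a \emph{block of level $n$}. Fix an integer $L\ge1$. The blocks of level $L$ in $[0,1)$ are the \emph{sites}. For each site $B$ let $\Omega_B\in\HH_B$ be a unit eigenvector for the largest eigenvalue of the reduced density of $\psi$. If $J$ is a union of blocks, let $\Omega_J$ be the tensor product of the $\Omega_B$ with $B\subset J$, and let $\Pi_J$ be the projection onto $\Omega_J$, tensored with the identity. Write $\Omega=\Omega_{[0,1)}$.

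\begin{definition}
A \emph{gate} of level $n\le L$ is an interval $I=B_{n,j}\cup\dots\cup B_{n,j+3}$ together with a vector $\zeta_I\in\HH_I$ orthogonal to $\Omega_I$. We put
\[
a_I=\|\zeta_I\|,\qquad Z_I=|\zeta_I\rangle\langle\Omega_I|\in A(I),\qquad X_I=Z_I-Z_I^* .
\]
A \emph{circuit} is a finite set of gates of levels $0,\dots,L$, at most one for each interval. It is ordered first by level, and then by the residue of $j$ modulo $4$. Gates of the same level and residue form a \emph{layer}; they are disjoint, and are ordered arbitrarily. We write $V(s)$ for the product of the unitaries $e^{sX_I}$, with the earlier gates acting first.
\end{definition}

Note that $\|X_I\|=a_I$. The goal of this section is the following proposition.

\begin{proposition}\label{circuit}
For every $L$ there is a circuit such that $V(1)\Omega\in\mathbb C\psi$ and $\sum_I|I|\,a_I^2\lesssim\eps^2$.
\end{proposition}

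To prepare for the proof, let $p_t^-\in N_t$ and $p_t^+\in N_t'$ be the minimal projections onto the leading Schmidt vectors of $\psi$ at the cut $t$. They are Borel in $t$, because the reduced densities are slices of $T_t$ and of its product with the flip. The vector
\[
y_t=p_t^-\psi=p_t^+\psi
\]
is a product across $t$, satisfies $\|\psi-y_t\|\le\eps$, and equals $\psi$ for $t\notin(0,1)$. Let $z_{n,j}$ be the average of $y_t$ over $B_{n,j}$, and put $d_{n,j}=\|z_{n,j+1}-z_{n,j}\|\le2\eps$.

\begin{lemma}\label{LP}
$\sum_{n\ge0}\sum_j\ell_nd_{n,j}^2\lesssim\eps^2$.
\end{lemma}

\begin{proof}
The function $t\mapsto\psi-y_t$ has norm at most $\eps$ in $L^2(\mathbb R;\HH)$. Let $\chi_0$ be its conditional expectation on the blocks of level $0$, and let $\chi_k$, $k\ge1$, be its martingale differences. Since $\chi_k$ is constant on the blocks of level $k$,
\[
\Big(\sum_j\ell_nd_{n,j}^2\Big)^{1/2}\le2\sum_{k\le n}(\ell_n/\ell_k)^{1/2}\|\chi_k\|_2 .
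\]
Now use Young's inequality and $\sum\|\chi_k\|_2^2\le\eps^2$.
\end{proof}

The next lemma is trivial with an error of order $\eps$. What matters is that the error is one of the square summable quantities just introduced.

\begin{lemma}\label{parallel}
For each $n$ there are Borel functions $\kappa_t^\pm\in[2/3,1]$ such that
\[
\|p_t^\pm z_{n,j}-\kappa_t^\pm y_t\|\lesssim d_{n,j-1}+d_{n,j},\qquad t\in B_{n,j}.
\]
\end{lemma}

\begin{proof}
Write $d=d_{n,j-1}+d_{n,j}$, $p^\pm=p_t^\pm$ and $y_t=\lambda\,\xi^-\otimes\xi^+$, with unit vectors $\xi^\pm$ and $\lambda=\|y_t\|$. Let $P\in N_t$ be the average of $p_s^-$ over $B_{n,j-1}$, and let $Q\in N_t'$ be the average of $p_s^+$ over $B_{n,j+1}$. Then $P\psi=z_{n,j-1}$ and $Q\psi=z_{n,j+1}$, so $\|P\psi-Q\psi\|\le d$. Put $u=\|(1-p^-)Pp^-\|$ and $v=\|(1-p^+)Qp^+\|$. We have
\[
\|p^-(1-p^+)P\psi\|=\|p^-P(1-p^-)\psi\|\le\eps u,\qquad\|p^-(1-p^+)Q\psi\|=\lambda v .
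\]
Thus $\lambda v\le d+\eps u$, and by symmetry $\lambda u\le d+\eps v$. It follows that $u,v\le2d$. Consequently
\[
p^-z_{n,j+1}=Qy_t=\kappa_t^-y_t+O(d),\qquad\text{where }\kappa_t^-=\langle\xi^+,Q\xi^+\rangle .
\]
Since $\|Qy_t-y_t\|=\|p^-(z_{n,j+1}-\psi)\|\le\eps$, we have $\kappa_t^-\in[2/3,1]$. The other sign is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{circuit}]
We choose the gates by descending induction on the level. Let $V_n$ be the product, at $s=1$, of the gates of level greater than $n$, so that $V_L=1$. A layer of level $k$ enlarges the support of an operator by at most $4\ell_k$ on each side. Hence conjugation by $V_n$ or $V_n^*$ enlarges it by less than $\ell_n$. Put
\begin{gather*}
F_{n,j}=\|(1-\Pi_{B_{n,j}})V_n^*z_{n,j}\|,\\
c_{n,k}=\sum_{|j-k|\le50}d_{n,j},\qquad f_{n,k}=c_{n,k}+\sum_{|j-k|\le50}F_{n,j}.
\end{gather*}
Suppose that $n\ge1$ and that all the $f_{n,k}$ are small. We claim that the gates of level $n$ can be chosen so that the gate beginning with $B_{n,k}$ has $a_I\lesssim f_{n,k}$, and so that
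\begin{equation}\label{clean}
\|(1-\Pi_{B_{n,k}})V_{n-1}^*z_{n,k}\|\lesssim f_{n,k}^2+c_{n,k}.
\end{equation}
Fix $k$ and abbreviate $c=c_{n,k}$, $f=f_{n,k}$, $r=f^2+c$, $B_j=B_{n,j}$, $\Pi_j=\Pi_{B_j}$ and $z=V_n^*z_{n,k}$. All indices below are within $30$ of $k$. For such indices, $V_n^*z_{n,j}=z+O(c)$ and $(1-\Pi_j)z=O(f)$.

\emph{Step 1: two separated blocks.} We show that
\begin{equation}\label{pairs}
\|(1-\Pi_i)(1-\Pi_j)z\|\lesssim r\qquad\text{if }j\ge i+4 .
\end{equation}
Put $u=V_n(1-\Pi_i)V_n^*$ and $v=V_n(1-\Pi_j)V_n^*$. For $t\in B_{i+2}$ we have $u\in N_t$ and $v\in N_t'$, so $\|uvy_t\|=\|uy_t\|\|vy_t\|/\|y_t\|$. As $u$ commutes with $p_t^+$, Lemma \ref{parallel} gives $\|uy_t\|\lesssim\|uz_{n,i+2}\|+c\lesssim f$. Likewise $\|vy_t\|\lesssim f$. Averaging over $t\in B_{i+2}$ proves (\ref{pairs}).

\emph{Step 2: the gate beginning with $B_j$.} Let
\[
Q_j=(1-\Pi_j)\Pi_{j-1}\Pi_{j-2}\Pi_{j-3},\qquad G=B_{j-6}\cup B_{j-5}\cup B_{j-4},
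\]
and let $P$ be the average of $(\kappa_t^-)^{-1}V_n^*p_t^-V_n$ over $t\in B_{j-5}$. By Lemma \ref{parallel}, $Pz=z+O(c)$. The operator $P$ is supported on $G$ and the half-line $G_-$ to the left of $G$, so it commutes with $Q_j$.

Compressing $P$ by $\Omega_G$ gives a positive operator $P_0$ on $\HH_{G_-}$ with $\operatorname{Tr}P_0\le3/2$. Indeed, $V_n^*N_tV_n$ lies between $A(G_-)$ and $A(G_-\cup G)$. It is therefore $B(\HH_{G_-}\otimes\mathcal K)$ for some decomposition $\HH_G=\mathcal K\otimes\mathcal K'$. The compression of a minimal projection in this factor has trace $\langle\Omega_G,(\rho\otimes1)\Omega_G\rangle\le1$, where $\rho$ is a density on $\mathcal K$.

It follows that $P_0$ has a unit eigenvector $\eta_-$ on whose orthogonal complement $P_0\le3/4$. Hence a vector $w$ satisfying $Pw=w+O(\delta)$ and $\Pi_Gw=w+O(\delta)$ is within $O(\delta)$ of a vector that has $\eta_-\otimes\Omega_G$ as a tensor factor. We argue in the same way with $p_t^+$ and $G'=B_{j+4}\cup B_{j+5}\cup B_{j+6}$ to obtain a vector $\eta_+$ on the half-line to the right of $G'$. Let $R$ be the projection onto
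\[
\eta_-\otimes\Omega_G\otimes\HH_{B_{j-3}\cup\dots\cup B_{j+3}}\otimes\Omega_{G'}\otimes\eta_+ .
\]
It commutes with $Q_j$. Taking $w=z$, and then $w=Q_jz$ together with (\ref{pairs}), we find
\[
Rz=z+O(f),\qquad RQ_jz=Q_jz+O(r).
\]
Let $w_0=\Pi_{j-3}\cdots\Pi_{j+3}RV_n^*z_{n,j}$. This is a multiple of $\eta_-\otimes\Omega_{B_{j-6}\cup\dots\cup B_{j+6}}\otimes\eta_+$, and $w_0=z+O(f)$, so $\|w_0\|\ge1/2$. With $I=B_j\cup\dots\cup B_{j+3}$, there is therefore a unique $\zeta_I\in\HH_I$ such that
\[
Z_Iw_0=RQ_jV_n^*z_{n,j}.
\]
This defines the gate, independently of $k$; it is zero if $B_j$ misses $[0,1)$. Writing $Z_j=Z_I$, we have
\begin{equation}\label{gate}
\Pi_jZ_j=0,\qquad\|Z_j\|\lesssim f,\qquad Z_jz=Q_jz+O(r).
\end{equation}

\emph{Step 3: proof of (\ref{clean}).} We have $V_{n-1}=V_nU$, where $U$ is the product of the four new layers. In $U(1-\Pi_k)U^*$ all the gates with $|j-k|>20$ cancel. Expanding the others to first order, we see that the left side of (\ref{clean}) equals
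\[
\Big\|(1-\Pi_k)\Big(z-\sum_{|j-k|\le20}(Z_j-Z_j^*)z\Big)\Big\|+O(f^2).
\]
Here $Z_j^*z=Z_j^*(1-\Pi_j)z=O(f^2)$. If $j\notin\{k-3,\dots,k\}$, then $Z_j$ commutes with $\Pi_k$, and so $(1-\Pi_k)Z_jz=O(f^2)$. By (\ref{gate}), it remains to estimate
\[
(1-\Pi_k)(1-Q_{k-3}-Q_{k-2}-Q_{k-1}-Q_k)z .
\]
The operator applied to $z$ is a function of the commuting projections $\Pi_i$. It vanishes on the range of $\Pi_{k-4}\Pi_{k-5}\Pi_{k-6}$: there, if $\Pi_k=0$, exactly one of the four $Q_j$ equals $1$, namely the first for which $\Pi_j=0$. So the vector is $O(r)$ by (\ref{pairs}), and the claim is proved.

\emph{Step 4: summation.} The vector $z_{n-1,i}$ is the mean of the $z_{n,k}$ with $B_{n,k}\subset B_{n-1,i}$. Thus (\ref{clean}) yields
\[
F_{n-1,i}\lesssim\sum_{B_{n,k}\subset B_{n-1,i}}(f_{n,k}^2+c_{n,k}).
\]
Since $F_{L,j}\le2\eps$ and $d_{n,j}\le2\eps$, induction shows that $F_{n,j}\lesssim\eps$ for all $n$ and $j$ when $\eps$ is small. In particular, the construction can be continued down to level $1$. Put $\mathbf F_n^2=\sum_j\ell_nF_{n,j}^2$ and $\mathbf d_n^2=\sum_j\ell_nd_{n,j}^2$. Then $\mathbf F_L\le2\eps$ and $\mathbf F_{n-1}\lesssim\eps\mathbf F_n+\mathbf d_n$. By Lemma \ref{LP}, $\sum_n(\mathbf F_n^2+\mathbf d_n^2)\lesssim\eps^2$, which gives the required bound for the gates of positive level. Finally, $F_{0,0}\lesssim\eps$ shows that $V_0^*\psi$ is within $O(\eps)$ of $\mathbb C\Omega$. A single gate $I=[0,4)$ of level $0$, with $a_I\lesssim\eps$, rotates $\Omega$ to a multiple of $V_0^*\psi$.
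\end{proof}

\section{Circuits and Cuts}\label{cuts}

The triangle inequality bounds the effect of a circuit across a cut $t$ by $\sum_{I\ni t}a_I$, over which we have no control. We show in this section that, on average over $t$, this sum may be replaced by the square root of $\sum_{I\ni t}a_I^2$.

A \emph{configuration} is a union $S$ of sites. Let $P_S$ be the product of the projections $1-\Pi_B$ for the sites in $S$ and $\Pi_B$ for the other sites. For $Y\in B(\HH)$ let $[Y]$ be the scalar matrix with entries $\|P_SYP_{S'}\|$. Then $\|Y\|\le\|[Y]\|$, and $[Y+Y']\le[Y]+[Y']$ and $[YY']\le[Y][Y']$ entrywise.

\begin{lemma}\label{square}
For any circuit there are functions $\mu_I\ge a_I^2$ on the intervals $I$, with $\int_I\mu_I\lesssim|I|a_I^2$, such that for every $t$ and every set $\mathcal C$ of gates containing $t$,
\[
\Big\|\sum_{I\in\mathcal C}[X_I]\Big\|^2\lesssim\sum_{I\in\mathcal C}\mu_I(t).
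\]
\end{lemma}

\begin{proof}
Let $\Gamma_j(t)$ be the union of the nine blocks of level $j$ centred on the one containing $t$. These intervals decrease with $j$, and a gate $I\ni t$ of level $n$ is properly contained in $\Gamma_n(t)$. Let $h_I(t)\ge1$ be the number of $j\in[n,L]$ with $\Gamma_j(t)\not\subset I$. If $h_I(t)>i$, then $t$ is within $5\ell_{n+i}$ of an endpoint of $I$. Hence $\int_Ih_I^2\lesssim|I|$.

Say that $j$ is \emph{marked} for $(S,t)$ if one of the nine blocks of $\Gamma_j(t)$ meets $S$ and another does not. Let $k_n(S,t)$ be the number of marked $j\in[n,L]$. We claim that
\begin{equation}\label{carleson}
\int_Bk_n(S,t)^2\,dt\lesssim\ell_n
\end{equation}
for each block $B$ of level $n$. If $j$ is marked, then $\Gamma_j(t)$ contains an endpoint of a component $G$ of $\mathbb R\setminus S$ with $|G\cap\Gamma_j(t)|\ge\ell_j$. Let $B^*$ be the common value of $\Gamma_n(t)$ for $t\in B$. Then
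\[
\int_Bk_n(S,t)\,dt\lesssim\sum_G\ \sum_{j:\ \ell_j\le|G\cap B^*|}\ell_j\lesssim|B^*|\lesssim\ell_n .
\]
Also $k_n^2\le2\sum_{j\ge n}1_{\{j\text{ marked}\}}k_j$, and whether $j$ is marked depends only on the block of level $j$ containing $t$. Applying the last estimate on each of these blocks, and then on $B$, gives (\ref{carleson}).

For a configuration $S\subset I$, let $\zeta_I(S)$ be the norm of the corresponding component of $\zeta_I$. Thus $\zeta_I(\emptyset)=0$ and $\sum_S\zeta_I(S)^2=a_I^2$. For $I$ of level $n$, define
\[
\mu_I(t)=a_I^2h_I(t)^2+\sum_{S\subset I}\zeta_I(S)^2k_n(S,t)^2 .
\]
The integral of $\mu_I$ is as stated. Since $[X_I]\le[Z_I]+[Z_I]^*$, it suffices to bound $\sum_{\mathcal C}[Z_I]$. For a nonnegative function $\phi$ on configurations,
\[
\sum_{I\in\mathcal C}([Z_I]\phi)(S)\le\sum_{I\in\mathcal C}\zeta_I(S\cap I)\,\phi(S\setminus I).
\]
We split the terms according to whether $S\setminus I$ meets $\Gamma_n(t)$, where $n$ is the level of $I$. Recall that at most four gates of each level contain $t$.

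Let $\mathcal S_I$ be the set of configurations that meet $\Gamma_n(t)$ but not $I$. The terms of the first kind have total $\ell^2$-norm at most $\sum_Ia_I\|1_{\mathcal S_I}\phi\|$. If $S'\in\mathcal S_I$, and $n_0\le L$ is the largest level for which $S'$ meets $\Gamma_{n_0}(t)$, then $h_I(t)\ge n_0-n+1\ge1$. Therefore $\sum_Ih_I(t)^{-2}1_{\mathcal S_I}\lesssim1$. By the Cauchy--Schwarz inequality, the square of the total norm is $\lesssim\sum_Ia_I^2h_I(t)^2\|\phi\|^2$.

In a nonzero term of the second kind, $n$ is marked for $(S,t)$, and $k_n(S,t)=k_n(S\cap I,t)$. Distinct marked levels $n$ give distinct positive values of $k_n(S,t)$, so the sum of $k_n(S,t)^{-2}$ over these terms is $O(1)$. The square of their sum is thus
\[
\lesssim\sum_{I\in\mathcal C}k_n(S\cap I,t)^2\,\zeta_I(S\cap I)^2\,\phi(S\setminus I)^2 .
\]
Summing over $S$ completes the proof.
\end{proof}

We must also account for gates that come close to $t$ without containing it. For $I\ni t$, let $K(I,t)$ be the set of gates $J$ for which there is a sequence $I=J_0,J_1,\dots,J_m=J$, $m\ge1$, in which each $J_i$ with $i\ge1$ is earlier than $J_{i-1}$, meets $J_{i-1}$, and does not contain $t$. Put $b_I(t)=\sum_{J\in K(I,t)}a_J$.

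\begin{lemma}\label{near}
$\int\sum_{I\ni t}a_Ib_I(t)\,dt\lesssim\sum_I|I|a_I^2$.
\end{lemma}

\begin{proof}
A sequence as above has at most four members of each level. So its members of level at least $j$ lie within $17\ell_j$ of $t$. Suppose that $I$ has level $n$ and that the sequence reaches level $k$. For $k\le j<n$, its first member of level at most $j$ omits $t$ and meets a member of level greater than $j$. It therefore has an endpoint within $17\ell_{j+1}$ of $t$. Hence $t$ belongs to
\[
\mathcal D_{k,n}=\{t:\operatorname{dist}(t,\ell_j\mathbb Z)\le17\ell_{j+1}\text{ for }k\le j<n\}.
\]
This set occupies the fraction $(34/100)^{n-k}$ of each block of level $k$. Let $q_k(t)^2$ be the sum of $a_J^2$ over the gates of level $k$ within $17\ell_k$ of the block of level $k$ containing $t$. Then $q_k$ is constant on these blocks, and $\sum_k\|q_k\|_2^2\lesssim\sum_I|I|a_I^2$. The integral in question is
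\[
\lesssim\sum_{k\le n}\int_{\mathcal D_{k,n}}q_nq_k\le\sum_{k\le n}(34/100)^{(n-k)/2}\|q_n\|_2\|q_k\|_2\lesssim\sum_k\|q_k\|_2^2 .\qedhere
\]
\end{proof}

We can now produce an operator that is almost additive across the cuts, and whose flow changes the entanglement of $\psi$ at a definite rate. Write $\partial_Xe_J(\psi)$ for the derivative of $e_J(e^{sX}\psi)$ at $s=0$.

\begin{proposition}\label{direction}
Let $\psi$ be $\eps$-decomposable, with $\eps$ small, and let $L\ge1$. There are a skew-adjoint $X\in B(\HH)$ and a function $\Lambda\ge0$ with $\int\Lambda\lesssim\eps^2$ that have the following properties.
\begin{enumerate}
\item[(i)] For each $t$ there are skew-adjoint $X_t^-\in N_t$ and $X_t^+\in N_t'$, depending only on the block of level $L$ containing $t$, such that
\[
\|X-X_t^--X_t^+\|\lesssim\Lambda(t)^{1/2}+\Lambda(t).
\]
\item[(ii)] For $J=[x,y)$, with the convention $\Lambda(\pm\infty)=0$,
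\[
|\partial_Xe_J(\psi)-2e_J(\psi)|\lesssim\eps\big(\Lambda(x)+\Lambda(y)+e_J(\Omega)^{1/2}\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Take the circuit of Proposition \ref{circuit} and put
\[
X=V'(1)V(1)^*,\qquad\Lambda(t)=\sum_{I\ni t}\big(\mu_I(t)+a_Ib_I(t)\big).
\]
The preceding lemmas give $\int\Lambda\lesssim\eps^2$. Fix one or two cuts, and call a gate \emph{crossing} if it contains one of them. To a crossing gate assign the weight $w_I=\mu_I(t)+a_Ib_I(t)$, where $t$ is one of the cuts that it contains. The total weight is at most $\Lambda_0$, the sum of the values of $\Lambda$ at the cuts.

Let $U(s)$ be the ordered product of the noncrossing gates. Then $V(s)=U(s)W(s)$, where $W(s)$ is the ordered product, over the crossing gates, of
\[
R_I(s)=U_I(s)^*e^{sX_I}U_I(s),
\]
and $U_I(s)$ is the product of the noncrossing gates earlier than $I$. The gates outside $K(I,t)$ cancel from this expression. After they are removed, $U_I-1$ has $C^1$-norm at most $2b_I(t)$. Consequently
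\[
R_I(s)=1+sX_I+E_I(s),\qquad\|E_I\|_{C^1}\lesssim a_I^2+a_Ib_I(t)\le w_I .
\]

Consider a run of consecutive crossing gates whose total weight $w$ is at most a small absolute constant $c_0$. By Lemma \ref{square}, $\delta=\|\sum[X_I]\|$, summed over the run, satisfies $\delta\lesssim w^{1/2}$, and we may assume $\delta\le1/2$. In the ordered product of the factors $1+sX_I$ over any part of the run, the coefficient $Y_k$ of $s^k$ satisfies $[Y_k]\le(\sum[X_I])^k$, so $\|Y_k\|\le\delta^k$. Each such product therefore has $C^1$-norm at most $4$. When we expand $\prod R_I$ in the $E_I$, the terms with $m\ge1$ factors $E_I$ have total $C^1$-norm at most $4^{m+1}(\sum\|E_I\|_{C^1})^m/m!$. Thus, over the run,
\begin{equation}\label{run}
\prod R_I(s)=1+sY+O(w)\ \text{ in }C^1,\qquad\|Y\|\lesssim w^{1/2}.
\end{equation}
If $\Lambda_0>c_0$, divide the crossing gates into $O(\Lambda_0)$ consecutive runs, each of which either has weight at most $c_0$ or is a single gate. Each run is unitary, and its derivative is $O(1+w)$, where $w$ is its weight. In all cases we obtain
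\begin{equation}\label{Wprime}
\|W'(1)\|\lesssim\Lambda_0^{1/2}+\Lambda_0 .
\end{equation}

For (i), use the single cut $t$. Then $U(s)$ is the product of a unitary in $N_t$ and a unitary in $N_t'$, so $U'(1)U(1)^*=X_t^-+X_t^+$. These operators depend only on the block containing $t$. The difference $X-U'(1)U(1)^*$ has norm $\|W'(1)\|$.

For (ii), use the finite endpoints of $J$, and put $D(s)=D_J(W(s)\Omega)$. Since $U(s)\otimes U(s)$ commutes with $T_J$, we have $e_J(V(s)\Omega)=\|D(s)\|^2$. Moreover,
\[
D'(1)=D(1)-D(0)+O(\Lambda_0).
\]
This follows from (\ref{run}) if $\Lambda_0\le c_0$, and from (\ref{Wprime}) and $\|D(s)\|\le2$ otherwise. Now $\partial_Xe_J(\psi)=2\operatorname{Re}\langle D(1),D'(1)\rangle$, while $\|D(1)\|^2=e_J(\psi)\le\eps^2$ and $\|D(0)\|^2=e_J(\Omega)$.
\end{proof}

Before returning to semigroups, we record the consequence for spin chains. It is not needed later.

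\begin{theorem}\label{spin}
There is an absolute constant $C$ with the following property. Let $\HH_1,\dots,\HH_m$ be finite dimensional, and let $\psi\in\HH_1\otimes\dots\otimes\HH_m$ be a unit vector that is within $\eps$ of a product across each of the $m-1$ cuts. Then there is a unitary $W$ such that $W\psi$ is an elementary tensor and, across each cut, $W$ is within $C\eps$ of a tensor product of two unitaries.
\end{theorem}

\begin{proof}
We may assume that $\eps$ is small. Let $e_k$ be the function $e_J$ for the first $k$ factors, let $e(\varphi)=\max_ke_k(\varphi)^{1/2}$, and let $\Delta_k(X)$ be the distance from $X$ to the operators that are additive across the $k$th cut. Suppose that $e=e(\varphi)$ is small and positive. Given a probability vector $(\pi_k)$, place the factors at points of $[0,1/2]$ with successive gaps $\pi_k/2$. For the resulting chain, $\varphi$ is $2e$-decomposable. Apply Proposition \ref{direction} with $L$ so large that distinct points lie in distinct sites, and integrate over the cuts. We obtain a skew-adjoint $X$ such that
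\[
\sum_k\pi_k\big(e^{-1}\Delta_k(X)+e^{-3}|\partial_Xe_k(\varphi)-2e_k(\varphi)|\big)\lesssim1 .
\]
The expressions in parentheses are convex in $X$. By the minimax theorem, one $X$ makes all of them $O(1)$. For sufficiently small $\sigma>0$, the unitary $\exp(-\sigma X)$ then reduces $e(\varphi)$ by at least $\sigma e/2$, and it is within $O(\sigma e)$ of a product unitary across each cut.

Let $G(W)$ be the maximum over the cuts of the distance from $W$ to the product unitaries. Minimize $e(W\psi)+G(W)/K$ over the unitary group, where $K$ is a large absolute constant. The minimum is at most $e(\psi)\lesssim\eps$, and the preceding paragraph shows that $e(W\psi)=0$ at a minimizer.
\end{proof}

\section{Approximation by Spatial Semigroups}\label{spatial}

Let $\beta$ be an $E_0$-semigroup on $M=B(H)$. Its product system consists of the Hilbert spaces
\[
E(t)=E_\beta(t)=\{\xi\in M:\beta_t(x)\xi=\xi x\text{ for all }x\in M\},
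\]
whose norm is the operator norm. Multiplication identifies $E(s)\otimes E(t)$ with $E(s+t)$, and $E(t)\otimes H$ with $H$. Put $A[x,y)=\beta_x(M)\cap\beta_y(M)'$. Left multiplication identifies $A[0,1)$ with $B(E(1))$. Since the product system is Borel, the algebras $N_t=A[0,t)$, $0\le t\le1$, form a chain on $E(1)$.

For $0\le r\le1$ define a unitary $\tau_r$ on $E(1)$ by $\tau_r(\xi\xi')=\xi'\xi$ for $\xi\in E(1-r)$ and $\xi'\in E(r)$. This is a Borel representation of $\mathbb R/\mathbb Z$, and
\begin{equation}\label{rotate}
\tau_rx\tau_r^*=\beta_r(x)\quad(x\in A[0,1-r)),\qquad\tau_r\beta_{1-r}(x)\tau_r^*=x\quad(x\in A[0,r)).
\end{equation}
Thus $\tau_r$ rotates the algebras of the arcs of the circle by $r$. As $e_J$ does not distinguish an arc from its complement, the function
\[
\Phi_\beta(\varphi)=\int_0^1\!\!\int_0^1\|(T_x-T_y)(\varphi\otimes\varphi)\|^2\,dx\,dy=2\iint_{0<x<y<1}e_{[x,y)}(\varphi)\,dx\,dy
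\]
is invariant under $\tau$.

Suppose that the unit vector $\psi$ is fixed by $\tau$. Then $\|(T_x-T_y)(\psi\otimes\psi)\|=\varrho(|x-y|)$ for a function $\varrho$ with $\varrho(t)=\varrho(1-t)$. Averaging the triangle inequality over a third point gives
\begin{equation}\label{sup}
\sup_t\varrho(t)\le2\Phi_\beta(\psi)^{1/2}.
\end{equation}
Furthermore, $\varrho(t)\to0$ as $t\to0$, by the continuity of translation in $L^1$ applied to $x\mapsto T_x(\psi\otimes\psi)$.

The following lemma is a standard averaging argument; compare \cite{Ch}.

\begin{lemma}\label{close}
If $\theta$ and $\theta'$ are unital normal endomorphisms of $B(H)$ and $\|\theta-\theta'\|\le\eta<1$, then $\theta'=\Ad w\circ\theta$ for a unitary $w$ with $\|w-1\|\le2\eta$.
\end{lemma}

\begin{proof}
Average $\theta'(u)\theta(u)^*$ over an amenable group of unitaries that generates $B(H)$, such as the finitary signed permutation matrices. The result is an intertwiner within $\eta$ of $1$. Let $w$ be its polar part.
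\end{proof}

If $\beta'_t=\Ad w_t\circ\beta_t$ with $\|w_t-1\|\le2\eta$, then $\xi\mapsto w_t\xi$ is a unitary from $E_\beta(t)$ to $E_{\beta'}(t)$. These unitaries are almost multiplicative. Indeed, the tensor product of those for $t_1,\dots,t_m$ is left multiplication by $w_{t_1}\beta_{t_1}(w_{t_2})\beta_{t_1+t_2}(w_{t_3})\cdots$, and so
\begin{equation}\label{almostmult}
\|w_{t_1}\otimes\dots\otimes w_{t_m}-w_{t_1+\dots+t_m}\|\le2(m+1)\eta .
\end{equation}

Now fix an $E_0$-semigroup $\alpha$ on $M$. Let $\mathfrak X$ be the set of pairs $(\beta,\psi)$, where $\beta$ is an $E_0$-semigroup on $M$ with $\|\alpha_t-\beta_t\|_{cb}\to0$ as $t\to0$, and $\psi\in E_\beta(1)$ is a unit vector fixed by the rotations. Give $\mathfrak X$ the metric
\[
\sup_{t\ge0}\|\beta_t-\beta'_t\|_{cb}+\|\psi-\psi'\| .
\]
A uniform limit of $E_0$-semigroups is an $E_0$-semigroup. By Lemma \ref{close} and (\ref{almostmult}) with $m=2$, a change of size $\eta$ in $(\beta,\psi)$ changes $\tau_r\psi$ and $\varrho(r)$ by $O(\eta)$, uniformly in $r$. Hence $\mathfrak X$ is complete, and $F(\beta,\psi)=\Phi_\beta(\psi)^{1/2}$ is continuous on it.

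\begin{proposition}\label{descent}
There is an absolute constant $K$ such that, whenever $\mathbf x\in\mathfrak X$ and $F(\mathbf x)$ is small and positive, there is $\mathbf x'\ne\mathbf x$ in $\mathfrak X$ with
\[
F(\mathbf x')+\operatorname{dist}(\mathbf x,\mathbf x')/K\le F(\mathbf x).
\]
\end{proposition}

\begin{proof}
Let $\mathbf x=(\beta,\psi)$, $\Phi=\Phi_\beta$ and $\eps=2F(\mathbf x)$. By (\ref{sup}), $\psi$ is $\eps$-decomposable. We first observe that $e_J(\Omega)\to0$ as $L\to\infty$, uniformly in $J$. Indeed, $T_J$ acts trivially on $\Omega_B\otimes\Omega_B$ unless the site $B$ contains an endpoint of $J$. For such a site, $\psi$ is within $O(\varrho(\ell_L))$ of a unit vector having $\Omega_B$ as a factor, so $\|D_{J\cap B}(\Omega)\|\lesssim\varrho(|J\cap B|)+\varrho(\ell_L)$.

Choose $L$ with $e_J(\Omega)^{1/2}\le\eps^2$ for all $J$, and let $X\in A[0,1)$ be given by Proposition \ref{direction}. Integrating part (ii) gives
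\[
\partial_X\Phi(\psi)\ge2\Phi(\psi)-O(\eps^3)\ge\Phi(\psi).
\]
Let $\bar X=\int_0^1\tau_rX\tau_r^*\,dr$. It commutes with $\tau$, and $\partial_{\bar X}\Phi(\psi)=\partial_X\Phi(\psi)$ because both $\psi$ and $\Phi$ are invariant. So for all sufficiently small $\sigma>0$,
\begin{equation}\label{gain}
\Phi(e^{-\sigma\bar X}\psi)^{1/2}\le(1-\sigma/4)F(\mathbf x).
\end{equation}

We transfer this change from the vector to the semigroup. For $0\le r<1$, write $X_r^+=\beta_r(Y_r)$ with $Y_r\in A[0,1-r)$. The function $Y_r$ is bounded, and it is weakly Borel since $Y_r=\xi_r^*X_r^+\xi_r$ for a Borel section of unit vectors $\xi_r\in E(r)$. Put $Y=\int_0^1Y_r\,dr$. We have $Y_r=\beta_s(Y_{r+s})$ whenever $r$ and $r+s$ lie in the same site. Therefore $\|\beta_s(Y)-Y\|\to0$ as $s\to0$.

Let $v_t$ be the unitary cocycle given by the Dyson series for $v_t'=\sigma v_t\beta_t(X)$, $v_0=1$, and define
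\[
u_t=e^{\sigma Y}v_t\beta_t(e^{-\sigma Y}),\qquad\beta'_t=\Ad u_t\circ\beta_t .
\]
Then $u$ is a unitary cocycle for $\beta$, $u_t\in A[0,t+1)$, and $\|u_t-1\|\to0$ as $t\to0$. The derivative of $u_1$ with respect to $\sigma$ at $\sigma=0$ is
\[
Y+\int_0^1\beta_s(X)\,ds-\beta_1(Y)=\int_0^1\big(Y_r+\beta_{1-r}(X-X_r^+)\big)\,dr .
\]
By Proposition \ref{direction}(i), replacing $X-X_r^+$ by $X_r^-$ changes this integral by $O(\eps)$. By (\ref{rotate}), the new integrand is $\tau_{1-r}(X_r^++X_r^-)\tau_{1-r}^*$, and its integral is $\bar X+O(\eps)$. Thus, for all sufficiently small $\sigma>0$,
\begin{equation}\label{uone}
\|u_1-e^{\sigma\bar X}\|\lesssim\sigma\eps .
\end{equation}

Since $\bar X$ commutes with $\beta_1(M)$, we get $\|\beta_1'-\beta_1\|_{cb}\lesssim\sigma\eps$. This estimate extends to all times. As $u_t$ commutes with $\beta_{t+1}(M)$,
\[
\beta'_{t+1}-\beta_{t+1}=\Ad u_t\circ\beta_t\circ(\beta_1'-\beta_1),\qquad t\ge0 .
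\]
As $\beta_1'$ is completely isometric, it follows that for every $t\ge0$,
\[
\|\beta_t'-\beta_t\|_{cb}\le\|\beta'_{1+t}-\beta_{1+t}\|_{cb}+\|(\beta_1-\beta_1')\circ\beta_t\|_{cb}\le2\|\beta_1'-\beta_1\|_{cb}.
\]

Finally, put $\psi'=u_1e^{-\sigma\bar X}\psi$. The maps $\xi\mapsto u_t\xi$ form an isomorphism of product systems from $E_\beta$ to $E_{\beta'}$. So $\psi'$ is fixed by the rotations, and $\mathbf x'=(\beta',\psi')$ belongs to $\mathfrak X$. By (\ref{gain}), $F(\mathbf x')\le(1-\sigma/4)F(\mathbf x)$. By (\ref{uone}) and the estimates that follow it, $\operatorname{dist}(\mathbf x,\mathbf x')\lesssim\sigma F(\mathbf x)$.
\end{proof}

\begin{theorem}\label{main}
Let $\alpha$ be an $E_0$-semigroup on $B(H)$ and let $\eta>0$. There is a spatial $E_0$-semigroup $\beta$ on $B(H)$ such that
\[
\sup_{t\ge0}\|\alpha_t-\beta_t\|_{cb}<\eta\qquad\text{and}\qquad\lim_{t\to0}\|\alpha_t-\beta_t\|_{cb}=0 .
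\]
\end{theorem}

\begin{proof}
Fix a unit vector $h\in H$, and let $p$ be the projection onto it. The range of $\alpha_t(p)$ is $E_\alpha(t)h$, so $\alpha_t(p)h=\xi_th$ for a unique $\xi_t\in E_\alpha(t)$, and $\|\xi_t\|\le1$. Given a small $\delta>0$, continuity gives $\|\xi_th-h\|\le\delta$ on some interval $0\le t\le t_0$. The theorem is unaffected by rescaling time, so we may take $t_0=1$. Then, for $s+t\le1$,
\[
\|\xi_s\xi_t-\xi_{s+t}\|=\|(\xi_s\xi_t-\xi_{s+t})h\|\le3\delta .
\]
In particular $\|\tau_r\xi_1-\xi_1\|\le6\delta$. The normalization $\psi_0$ of $\int_0^1\tau_r\xi_1\,dr$ is fixed by the rotations and is within $O(\delta)$ of each $\xi_t\xi_{1-t}$. So $\mathbf x_0=(\alpha,\psi_0)$ belongs to $\mathfrak X$, and $F(\mathbf x_0)\lesssim\delta$.

Ekeland's principle \cite{Ek}, applied to the continuous function $F\ge0$ on the complete space $\mathfrak X$, provides $\mathbf x=(\beta,\psi)$ such that
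\begin{gather*}
F(\mathbf x)+\operatorname{dist}(\mathbf x_0,\mathbf x)/K\le F(\mathbf x_0),\\
F(\mathbf x')+\operatorname{dist}(\mathbf x,\mathbf x')/K>F(\mathbf x)\quad\text{for all }\mathbf x'\ne\mathbf x .
\end{gather*}
The first inequality shows that $F(\mathbf x)$ and $\operatorname{dist}(\mathbf x_0,\mathbf x)$ are $O(\delta)$. The second, with Proposition \ref{descent}, forces $F(\mathbf x)=0$.

It remains to see that $\beta$ is spatial. By (\ref{sup}), $e_J(\psi)=0$ for every $J$, so $\psi$ is an elementary tensor for every partition of $[0,1)$ into intervals. Let $\mathcal L_t\subset E_\beta(t)$ be the line spanned by its factor on $[0,t)$. By rotation invariance, its factor on $[s,s+t)$ spans the same line. Hence $\mathcal L_s\mathcal L_t=\mathcal L_{s+t}$ for $s+t\le1$. Setting $\mathcal L_t=(\mathcal L_{t/n})^n$ for $n\ge t$, we obtain a Borel product subsystem of $E_\beta$ with one-dimensional fibres. Every Borel multiplier of $(0,\infty)$ is trivial \cite[Section 3.4]{Arv03}, so this subsystem has a multiplicative Borel section of unit vectors. That section is a unit for $\beta$.
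\end{proof}

Every unital quantum Markov semigroup on $B(H_0)$ is the compression of an $E_0$-semigroup on some $B(H)$ with $H\supset H_0$ \cite{Bh}. So we have the following consequence.

\begin{corollary}
If $\Theta$ is a unital quantum Markov semigroup on $B(H_0)$ and $\eta>0$, there is a spatial $E_0$-semigroup on some $B(H)$, $H\supset H_0$, whose compression to $B(H_0)$ is within $\eta$ of $\Theta_t$ in the completely bounded norm for all $t\ge0$.
\end{corollary}

We do not assert that the compressions in the corollary themselves form a semigroup.

\section{Semigroups of Type I}\label{typeone}

We show, finally, that semigroups of type II cannot be dispensed with in Theorem \ref{main}. Tsirelson \cite[Sections 1 and 2]{Ts00} constructed a product system of type II in which $E(t)$ is the $L^2$-space of the measure class of the zeros in $[0,t]$ of a Brownian motion started away from $0$. Each probability measure $\nu$ that is absolutely continuous for this class gives a unit vector $\sqrt\nu$. Multiplication is concatenation of sets, the empty set defines a unit $\Omega_t$, and scaling identifies the spaces $E(t)$ with one another compatibly with multiplication. Let $\alpha$ be an $E_0$-semigroup with this product system.

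Let $\mathcal Z$ be the zero set of a Brownian motion that is at $1$ at time $-1$. For an interval $I$ with zeros on both sides, let $g$ and $d$ be the nearest zeros to its left and right, measured in the affine coordinate in which $I=[0,1)$. By the regenerative property and scaling, the conditional law of $\mathcal Z\cap I$ given $\mathcal Z\setminus I$ is, in that coordinate, a measure $\nu_{g,d}$ that does not depend on $I$. Put $\Sigma=[-\frac23,-\frac13]\times[\frac43,\frac53]$. Let $\mathcal G$ be the event that $(g,d)\in\Sigma$ for $I=[0,1)$, and let $\pi$ be the law of $(g,d)$ given $\mathcal G$.

The renewal density of $\mathcal Z$ is a multiple of $t^{-1/2}$, and the intensity of its gaps is a multiple of $t^{-3/2}$. From this we see that $\pi$ has a bounded density. We also see that if the motion is at $0$ at a time between $|I|$ and $3|I|$ before the start of $I$, then $(g,d)$ has a density bounded below on $\Sigma$. Its law thus dominates $c\pi$ for an absolute constant $c>0$. Define a normal state on $B(E(1))$ by
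\[
\omega(Q)=\int\langle\sqrt{\nu_{g,d}},Q\sqrt{\nu_{g,d}}\rangle\,d\pi(g,d),
\]
and let $2p=\mathbb P(\mathcal Z\cap[0,1)\ne\emptyset\mid\mathcal G)=1-\omega(|\Omega_1\rangle\langle\Omega_1|)$. Then $p>0$.

\begin{lemma}\label{branch}
There is an integer $m$ with the following property. Let $Q$ be a projection on $E(1)$ with $\omega(Q)\ge p$, and let $Q_1,\dots,Q_m$ be its rescaled copies on the $m$ equal subintervals $I_1,\dots,I_m$ of $[0,1)$. Then the spectral projection $R$ of $\sum Q_i$ for $[2,\infty)$ satisfies $\omega(R)\ge3p/2$.
\end{lemma}

\begin{proof}
Put $f(g,d)=\langle\sqrt{\nu_{g,d}},Q\sqrt{\nu_{g,d}}\rangle$, so that $\pi(f\ge p/2)\ge p/2$. Call $i$ \emph{good} if $i$ is even, $i<m$, and the pair $(g_i,d_i)$ belonging to $I_i$ lies in $\Sigma$ and satisfies $f(g_i,d_i)\ge p/2$.

Condition on the part of $\mathcal Z$ outside the intervals $I_i$ with $i$ even and $i<m$. This determines $\mathcal G$. It also determines the good indices, since for these $g_i$ and $d_i$ lie in the neighbouring intervals. The square root of the law of $\mathcal Z\cap[-1,2)$ is the direct integral of the square roots of the conditional laws, and these have a tensor factor $\sqrt{\nu_{g_i,d_i}}$ for each good $i$. So, conditionally, the projections $Q_i$ with $i$ good are independent events, each of probability at least $p/2$. It therefore suffices to show, for each $k$, that the probability that $\mathcal Z$ meets $[0,1)$ and fewer than $k$ indices are good tends to $0$ as $m\to\infty$, uniformly in $Q$.

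Let $t_1$ be the first positive zero, and let $t_{j+1}$ be the first zero after $t_j+6/m$. If $t_j<1-6/m$, take the first even $i$ such that $I_{i-1}$ starts at or after $t_j$. Whether $i$ is good is decided by time $t_j+5/m$. By the strong Markov property, it is good with conditional probability at least $cp/2$. The number of these trials does not depend on $Q$. It tends to infinity almost surely on the event that $\mathcal Z$ meets $[0,1)$, because the intersection is then infinite. This proves the assertion.
\end{proof}

\begin{theorem}\label{typeI}
For the semigroup $\alpha$ of Brownian zeros there is $\eta>0$ such that
\[
\limsup_{t\to0}\|\alpha_t-\beta_t\|\ge\eta
\]
for every $E_0$-semigroup $\beta$ of type I on the same $B(H)$.
\end{theorem}

\begin{proof}
Let $m$ be as in Lemma \ref{branch}, and let $\eta$ be a sufficiently small multiple of $p/m$. Suppose that $\|\alpha_t-\beta_t\|\le\eta$ for all small $t$, and let $w_t:E_\alpha(t)\to E_\beta(t)$ be the unitaries furnished by Lemma \ref{close}. By Arveson's classification, $E_\beta$ is a system of symmetric Fock spaces. Its number operators $\mathcal N_t$ are additive under multiplication, and the kernel of $\mathcal N_t$ is spanned by the value $\Omega_t'$ of the vacuum unit. Put $Q_t^k=w_t^*1_{[k,\infty)}(\mathcal N_t)w_t$, and let $\omega_t$ be the rescaling of $\omega$ to $E_\alpha(t)$.

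Both $\Omega_t$ and $\Omega_t'$, regarded as isometries on $H$, tend strongly to $1$. Evaluating at a unit vector of $H$ shows that $\|w_t\Omega_t-\Omega_t'\|\le3\eta$ for small $t$. So there is $t_0>0$ such that $\omega_t(Q_t^1)\ge2p-O(\eta)\ge p$ for all $t\le t_0$.

Suppose that $\omega_t(Q_t^k)\ge p$ for all $t\le t_0$. Apply Lemma \ref{branch} to $Q^k_{t/m}$. The unitary $w_{t/m}^{\otimes m}$ carries the resulting projection $R$ to a subprojection of $1_{[2k,\infty)}(\mathcal N_t)$. By (\ref{almostmult}),
\[
\omega_t(Q_t^{2k})\ge3p/2-O(m\eta)\ge p\qquad(t\le t_0).
\]
By induction, $\omega_t(Q_t^{2^j})\ge p$ for all $j$. This is impossible, because $\omega_t$ is normal and the projections $Q_t^k$ decrease to $0$.
\end{proof}

\end{document}
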